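\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\co}{\mathcal O}
\newcommand{\cf}{\mathcal F}
\newcommand{\ch}{\mathcal H}
\newcommand{\cl}{\mathcal L}
\newcommand{\ct}{\mathcal T}
\newcommand{\fd}{\mathfrak d}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
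\theoremstyle{remark}
\newtheorem{nb}[theorem]{Note}
\newtheorem{example}[theorem]{Example}

\begin{document}
\setcounter{tocdepth}{2}

\title[Distribution of the different]{Distribution of the different in class groups of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article concerns the position of the different in the class group of a
global field. By a theorem of Hecke, its class is always a square. We show that
over function fields this is the only statistical constraint.

More precisely, fix $d\geq 3$, a finite abelian group $H$, and a sufficiently
large finite field $\FF_q$ of characteristic prime to $d!\,|H|$. Let $K$ run over
the extensions of $\FF_q(t)$ of degree $d$ that have squarefree discriminant and
split at infinity, and let $\varphi$ run over the surjections from the class
group of $K$ to $H$. We prove that the image of the different under $\varphi$ is
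equidistributed in $2H$, with a power-saving error. The order of $H$ may have
factors in common with $2$, $d$, and $q-1$.

We also show that in every degree $d\geq3$ a positive proportion of these fields
are locally monogenic but not monogenic, and that for $d\geq 5$ a positive
proportion are not cut out by a binary form. Further consequences are the
equidistribution of root numbers of class group characters, and the limiting
probability that a curve has an $r$-spin structure over its field of definition.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we study the class of the different $\fd_K$ in the class group
$\Cl(\co_K)$, as $K$ varies among the extensions of $\FF_q(t)$ of a given degree.
Here $\co_K$ is the integral closure of $\FF_q[t]$. If $C$ is the smooth
projective curve with function field $K$, then the class of $\fd_K$ is the
restriction of the canonical class $\omega_C$ to $\Spec\co_K$.

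Hecke proved that the class of the different of a number field is a square
\cite[Satz 176]{hecke}. The same is true for function fields; that is, every curve
over a finite field has a rational theta-characteristic (see \cite{armitage} or
\cite[Chapter XIII, \S12]{weil}). It is natural to ask whether the different
satisfies any further law, either exactly or on average. For example, is it more
likely than other squares to be a cube, or a fourth power, or trivial?

The question has a bearing on monogenicity, since the different of a monogenic
ring is principal. Alp\"oge, Bhargava, and Shnidman showed that a positive
proportion of cubic and quartic number fields are not monogenic although they
have no local obstruction to being so \cite{abs-cubic,abs-quartic}. Their methods
are special to those two degrees.

The distribution of the class group itself is the subject of conjectures of
Cohen--Lenstra \cite{cohen-lenstra} and Cohen--Martinet \cite{cohen-martinet},
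with corrections for roots of unity due to Malle \cite{malle} and Sawin--Wood
\cite{sawin-wood}, among others. Over $\FF_q(t)$, Ellenberg, Venkatesh, and
Westerland \cite{evw} related the moments of this distribution to the homology of
Hurwitz spaces. The moments were computed in great generality as $q\to\infty$ in
\cite{lwz,sawin-wood}, and the computation of the stable homology by Landesman
and Levy \cite{ll1,ll2} has made them accessible for fixed large $q$.

Less is known about particular elements of the class group. The closest earlier
work is that of Wood \cite{wood-local}, who introduced moments for a class group
with a marked element and studied the class of a prime above a fixed split place
of a quadratic field. The different does not fit into that setting, since it is a
product over a set of primes that moves with $K$ and has unbounded degree. We know
of no earlier result on its distribution in degree $d\geq3$. This article has two
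purposes: to determine that distribution over $\FF_q(t)$, and to draw the
consequences for monogenicity and for roots of the canonical bundle.

\subsection{Results and Outline of the Paper}

\subsubsection{Topology}
A surjection $\varphi$ from the class group to a finite abelian group $H$
corresponds to an unramified $H$-cover $D\to C$. The composite covers
$D\to C\to\PP^1$, suitably marked, are the points of a Hurwitz space $\ch_n$. In
Section~\ref{covers} we restrict $D$ to the ramification divisor of $C$ and take
the norm. The result is an $H$-torsor $\ct_n$ over $\ch_n$ whose Frobenius
elements are the values $\varphi(\fd_K)$.

The main step is to show that the monodromy of $\ct_n$ contains all translations
by $2H$, on every component of $\ch_n$. This is done in Section~\ref{monodromy}.
The corresponding phenomenon on the moduli space of curves, where the Torelli
group translates the roots of the canonical bundle, goes back to Sipe
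\cite{sipe}. We then dominate $\ct_n$ by the Hurwitz space of a connected rack, so
that the theorem of Landesman and Levy, recalled in Section~\ref{background},
turns this statement about monodromy into the vanishing of twisted cohomology in a
range. (For other vanishing theorems on Hurwitz spaces with rank-one coefficients,
see Ellenberg--Shusterman \cite{es}.) In Section~\ref{components} we determine the
connected components of $\ch_n$ for every $H$.

\subsubsection{Arithmetic}
Section~\ref{moments} contains the main result, Theorem~\ref{main}. For $K$ of
degree $d\geq 3$, split at infinity and with squarefree discriminant, and for
fixed large $q$, it says that the average number of surjections
$\varphi:\Cl(\co_K)\to H$ with $\varphi(\fd_K)=h$ tends to
$$
\frac{|(\wedge^2H)[q-1]|}{|H|^{d-1}\,|2H|}
$$
for every $h\in2H$. By Hecke's theorem there are no such surjections for other
$h$.

In Section~\ref{applications} we treat monogenicity, binary forms, and root
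numbers, still with $q$ fixed. In Section~\ref{distributions} we pass from moments
to probabilities. Our lower bound for $q$ depends on $H$, so here, as in
\cite{evw}, we let $q$ tend to infinity after the discriminant. Finally,
Section~\ref{general} gives a version for all pointed curves of a fixed genus.

We prove nothing about number fields. For them, our results suggest the
conjecture that, among fields of degree $d\geq3$ with squarefree discriminant, the
$p$-part of the different is distributed as the square of a uniformly random
element of the $p$-part of the class group.

\subsection{Conventions and Notation}

Throughout, $d\geq3$ is a fixed integer, $H$ is a finite abelian group, and
$N=d!\,|H|$. Abelian groups, including class groups, are written additively, and
$A[m]$ is the $m$-torsion subgroup of $A$. The integer $n$ is always even. A
\emph{curve} is smooth, projective, and geometrically connected. We write
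$\Conf_n$ for the space of unordered $n$-tuples of distinct points of
$\mathbb A^1$, and $B_n$ for the braid group. The complex manifold $\Conf_n(\CC)$
is a $K(B_n,1)$.

\section{Marked Covers and the Ramification Torsor}

\subsection{Reflections and Marked Covers}\label{covers}

We begin with the group theory. Let $\Omega=\{1,\dots,d\}\times H$, with $H$
acting by translation on the second factor. The group of $H$-equivariant
permutations of $\Omega$ is $W=H^d\rtimes S_d$. Write $he_i$ for the element of
$H^d$ with $h$ in the $i$th place and zero elsewhere. Let $H^d_0\subset H^d$ be
the subgroup of elements whose coordinates sum to zero, and let
$$G=H^d_0\rtimes S_d.$$
This is a normal subgroup of $W$.

\begin{defn}
For $i\neq j$ and $h\in H$, the \emph{reflection} $r_{ij}(h)$ is the involution of
$\Omega$ that exchanges $(j,y)$ with $(i,y+h)$ for every $y\in H$ and fixes all
other points. We denote the set of reflections by $c$.
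\end{defn}

We have $r_{ij}(h)=r_{ji}(-h)$ and $r_{ij}(h)r_{ij}(0)=h(e_i-e_j)$. For $x\in H^d$
we also have
\begin{equation}\label{conj}
x\,r_{ij}(h)\,x^{-1}=r_{ij}(h+x_i-x_j).
\end{equation}
Thus $c$ generates $G$, and since $d\geq3$, it is a single conjugacy class of $G$.

\begin{lemma}\label{generation}
A subgroup $\Gamma\subset W$ that is generated by reflections and is transitive on
$\Omega$ is equal to $G$.
\end{lemma}

\begin{proof}
Choose $d-1$ reflections in $\Gamma$ whose underlying transpositions form a tree
on $\{1,\dots,d\}$. By \eqref{conj}, after conjugating by an element of $H^d$ we
may assume that they all have the form $r_{ij}(0)$. Then $S_d\subset\Gamma$. The
set $H'$ of $h$ such that $h(e_1-e_2)\in\Gamma$ is a subgroup of $H$, and
$r_{ij}(h)\in\Gamma$ if and only if $h\in H'$. Therefore $\Gamma$ preserves
$\{1,\dots,d\}\times H'$, and transitivity gives $H'=H$.
\end{proof}

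\begin{defn}
A \emph{marked cover} over an algebraically closed field in which $N$ is
invertible consists of the following:
\begin{enumerate}
\item a map of curves $C\to\PP^1$ of degree $d$, simply branched over $n$ points
of $\mathbb A^1$ and unramified elsewhere;
\item a connected $H$-torsor $D\to C$; and
\item an $H$-equivariant bijection from $\Omega$ to the fibre of $D$ over
$\infty$.
\end{enumerate}
\end{defn}

The monodromy group of $D\to\PP^1$ is a transitive subgroup of $W$, generated by
inertia elements. Since $D\to C$ is \'etale, the inertia elements are reflections,
so the monodromy group is $G$ by Lemma~\ref{generation}. Conversely, a connected
$G$-cover of $\PP^1$ with inertia in $c$, unramified at $\infty$ and with a chosen
point over $\infty$, gives a marked cover by means of the action of $G$ on
$\Omega$.

Marked covers therefore have a fine moduli scheme $\ch_n$ over $\ZZ[1/N]$, which
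is finite and \'etale over $\Conf_n$ (see \cite{romagny-wewers} and
\cite[\S11]{lwz}). Its fibre over a complex point is the set $X_n$ of tuples in
$c^n$ that generate $G$ and have product $1$. The standard generators of $B_n$ act
on adjacent entries by $(r,r')\mapsto(rr'r^{-1},r)$.

The ramification divisor $R$ of the universal map $C\to\PP^1$ is finite \'etale of
degree $n$ over $\ch_n$. At a geometric point of $\ch_n$, two sections of
$D|_R\to R$ differ by a function from $R$ to $H$.

\begin{defn}
The \emph{ramification torsor} $\ct_n\to\ch_n$ is the norm of the $H$-torsor
$D|_R$. That is, it is the scheme of sections of $D|_R\to R$, with two sections
identified when the values of their difference sum to zero. For a character $\chi$
of $H$, we denote the associated rank-one local system on $\ch_n$ by $\cl_\chi$.
\end{defn}

\subsection{Background on Hurwitz Spaces}\label{background}

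We need three known results. Recall that a \emph{rack} is a set $Q$ with an
operation $\triangleright$ such that each map $p\triangleright(\cdot)$ is an
automorphism of $(Q,\triangleright)$. It is \emph{connected} if these
automorphisms generate a transitive group. The braid group acts on $Q^n$ by the
moves $(p,p')\mapsto(p\triangleright p',p)$.

\begin{theorem}[Landesman--Levy {\cite[\S1.4]{ll1}, \cite[\S1.4]{ll2}}]\label{LL}
For every finite connected rack $Q$ there are positive constants $I$ and $J$ with
the following property. If $n>Ii+J$ and $\Gamma\subset B_n$ is the stabilizer of an
$n$-tuple that generates $Q$, then the restriction map
$H^i(B_n,\QQ)\to H^i(\Gamma,\QQ)$ is an isomorphism.
\end{theorem}

Let $U$ be the group with generators $[r]$ for $r\in c$, and relations
$[r][r'][r]^{-1}=[rr'r^{-1}]$.

\begin{theorem}[Conway--Parker; see {\cite[Appendix]{fried-volklein}, \cite[Theorem 3.1]{wood-lifting}}]\label{CP}
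For $n$ sufficiently large, two tuples in $c^n$ that generate $G$ lie in the same
$B_n$-orbit if and only if they have the same product in $U$.
\end{theorem}

The last result is a consequence of the existence of a normal crossings
compactification of the ordered configuration space over $\ZZ$; see
\cite[Proposition 7.7 and the proof of Proposition 7.8]{evw}.

\begin{fact}\label{comparison}
Let $Y$ be a finite \'etale cover of $\Conf_n$ over $\ZZ[1/N]$, let $q$ be prime
to $N$, and let $\ell$ be a prime not dividing $q$. Specialization identifies the
connected components of $Y_{\overline\FF_q}$ with those of $Y_\CC$. It also
identifies their $\QQ_\ell$-cohomology, compatibly with automorphisms of the
cover.
\end{fact}

\subsection{Monodromy of the Torsor}\label{monodromy}

Let $\tilde c$ be the set of unordered pairs $p=\{(i,y),(j,z)\}$ of points of
$\Omega$ with $i\neq j$. Each such pair is a $2$-cycle of a unique reflection
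$r_p$. The group $H$ acts freely on $\tilde c$ by translation, and $p\mapsto r_p$
identifies the quotient with $c$. The operation
$$p\triangleright p'=r_p(p')$$
makes $\tilde c$ a rack. Since $d\geq3$, two coordinates of an element of $H^d_0$
may be chosen freely. Hence $G$ is transitive on $\tilde c$, and the rack is
connected.

A point of $D$ above a ramification point of $C$ is a $2$-cycle of the local
monodromy. So over the complex point of $\ch_n$ given by $x\in X_n$, the sections
of $D|_R$ are the lifts $\tilde x\in\tilde c^{\,n}$ of $x$, and braids act on them
by the rack moves. The stabilizer $\Gamma_x\subset B_n$ of $x$ is the fundamental
group of the component of $\ch_n(\CC)$ through $x$. It acts on the fibre of
$\ct_n$ by translations, which gives a homomorphism
$$\lambda_x:\Gamma_x\to H.$$

\begin{proposition}\label{translations}
If $n>2|c|$, then for every $x\in X_n$ the image of $\lambda_x$ contains $2H$.
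\end{proposition}

\begin{proof}
The image depends only on the orbit of $x$. Some reflection $r$ occurs at least
three times in $x$. An entry can be moved to the left unchanged, at the cost of
conjugating the entries that it passes. So we may assume that $x=(r,r,x')$, where
$x'$ still contains $r$ and therefore generates $G$. Choose a lift
$\tilde x=(p_1,p_2,\tilde x')$.

We use two moves familiar from the proof of Theorem~\ref{CP}. For any
$p\in\tilde c$, there are braids giving
\begin{align*}
(p_1,p_2,p)&\longmapsto(r^2(p),p_1,p_2)=(p,p_1,p_2),\\
(p,p_1,p_2)&\longmapsto(r_p(p_1),r_p(p_2),p).
\end{align*}
By the first move, the block $(p_1,p_2)$ can be slid to any position without
changing any entry. Slide it to the right of an entry $p$ of $\tilde x'$, apply
the second move, and slide it back. The result is $(r_p(p_1),r_p(p_2),\tilde x')$,
whose first two entries again lie over a single reflection. Since $x'$ generates
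$G$, repeating this process gives, for each $\gamma\in G$, a braid $\beta_\gamma$
such that
$$\beta_\gamma\,\tilde x=(\gamma(p_1),\gamma(p_2),\tilde x').$$

Now write $r=r_{ij}(a)$, choose an index $k$ different from $i$ and $j$, and for
$h\in H$ take $\gamma=h(e_i+e_j-2e_k)\in H^d_0$. This element translates both $p_1$
and $p_2$ by $h$. Thus $\beta_\gamma$ lies in $\Gamma_x$, and
$\lambda_x(\beta_\gamma)=2h$.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{vanishing}
There are positive constants $I$ and $J$, depending only on $d$ and $H$, such that
the following statements hold whenever $n>Ii+J$.
\begin{enumerate}
\item For each component $Z$ of $\ch_n(\CC)$, the map
$H^i(\Conf_n(\CC),\QQ)\to H^i(Z,\QQ)$ is an isomorphism.
\item For each character $\chi$ of $H$ with $\chi^2\neq1$, we have
$H^i(\ch_n(\CC),\cl_\chi)=0$.
\end{enumerate}
\end{theorem}

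\begin{proof}
Take the constants of Theorem~\ref{LL} for the rack $\tilde c$, and increase $J$
so that $J\geq2|c|$. Let $\tilde x$ be a lift of $x\in X_n$. The subrack generated
by $\tilde x$ is stable under $G$, so it is all of $\tilde c$. Consider the chain
of subgroups of finite index
$$\Gamma_{\tilde x}\subset\ker\lambda_x\subset\Gamma_x\subset B_n,$$
where $\Gamma_{\tilde x}$ is the stabilizer of $\tilde x$. By transfer, each
restriction map on $H^i(\cdot,\QQ)$ is injective. Their composite is an
isomorphism by Theorem~\ref{LL}, so each of them is an isomorphism. This proves
(1).

By Shapiro's lemma,
$$H^i(\ker\lambda_x,\CC)=\bigoplus_\psi H^i(\Gamma_x,\psi\circ\lambda_x),$$
where $\psi$ runs over the characters of the image of $\lambda_x$. We have just
seen that the summand for the trivial character accounts for the whole left side,
so the other summands vanish. If $\chi^2\neq1$, then $\chi\circ\lambda_x$ is
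non-trivial by Proposition~\ref{translations}, and (2) follows.
\end{proof}

\begin{nb}
The hypothesis $d\geq3$ is used both for the connectedness of $\tilde c$ and for
the choice of $k$. It cannot be dropped: the different of
$\FF_q[t,\sqrt f\,]$ is generated by $\sqrt f$.
\end{nb}

\subsection{Connected Components}\label{components}

Let $m=|H|$. For a marked cover, the torsor $D$ gives a homomorphism
$$H^2(H,\ZZ/m)\to H^2(C,\ZZ/m)=\Hom(\mu_m,\ZZ/m),$$
or dually, a homomorphism $\mu_m\to H_2(H,\ZZ/m)$. This construction works in
families. Over $\CC$ it sends $e^{2\pi i/m}$ to the image of the fundamental class
of $C$, which lies in the subgroup $H_2(H,\ZZ)=\wedge^2H$. We thus have a morphism
$$\iota:\ch_n\to\Hom(\mu_m,\wedge^2H)$$
to a finite \'etale scheme over $\ZZ[1/N]$, and $\iota$ does not depend on the
marking. The following is a computation of the lifting invariant of
\cite{wood-lifting} for our group $G$.

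\begin{proposition}\label{pi0}
For $n$ sufficiently large, $\iota$ induces a bijection on the connected
components of every geometric fibre.
\end{proposition}

\begin{proof}
By Fact~\ref{comparison} we may work over $\CC$. For large $n$ there is a simple
cover $C\to\PP^1$ as in the definition, and its genus $g=n/2-d+1$ is large. Every
element of $\wedge^2H$ can then be written as $\sum_{i=1}^ga_i\wedge b_i$, where
the $a_i$ and $b_i$ generate $H$. Sending a symplectic basis of $H_1(C,\ZZ)$ to
these elements defines a connected $H$-torsor. Thus $\iota$ is surjective.

It remains to show that there are at most $|\wedge^2H|$ components. By
Theorem~\ref{CP}, the components inject into a fibre of the homomorphism
$U\to G\times\ZZ$ given by $[r]\mapsto(r,1)$. So the proposition follows from the
next lemma.
\end{proof}

\begin{lemma}
The kernel of $U\to G\times\ZZ$ has order at most $|\wedge^2H|$.
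\end{lemma}

\begin{proof}
An element of $U$ acts on the generators $[r]$ by conjugation through its image in
$G$. Hence the elements $[r]^2$ are central, and as they are conjugate, they are
all equal. Let $\tilde G$ be the quotient of $U$ by this element. Since its image
in $\ZZ$ is non-zero, the kernel in question injects into the central subgroup
$M=\ker(\tilde G\to G)$.

The elements $s_{ij}=[r_{ij}(0)]$ of $\tilde G$ satisfy the defining relations
among transpositions, so they generate a copy of $S_d$. Put
$t_{ij}(h)=[r_{ij}(h)]s_{ij}$. Conjugation by $S_d$ permutes the indices of these
elements, and
$$t_{ij}(0)=1,\qquad t_{ij}(-h)=t_{ji}(h)=t_{ij}(h)^{-1}.$$
If $T$ is the subgroup that they generate, then $\tilde G=T\rtimes S_d$, and $T$ is
a central extension of $H^d_0$ by $M$.

Let $i$, $j$, and $k$ be distinct. Conjugating $[r_{jk}(a)]$ by $t_{ij}(h)$ and
using \eqref{conj}, we find that
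\begin{equation}\label{relation}
t_{ij}(h)\,t_{jk}(a)\,t_{ik}(h)^{-1}=t_{jk}(a-h).
\end{equation}
The cases $a=h$ and $a=0$ give
\begin{equation}\label{commute}
t_{ij}(h)t_{jk}(h)=t_{ik}(h)=t_{jk}(h)t_{ij}(h).
\end{equation}
The commutator $b(h,a)$ of $t_{ij}(h)$ and $t_{jk}(a)$ lies in $M$. Since $M$ is
central in $\tilde G$, this commutator is biadditive and does not depend on
$(i,j,k)$. By \eqref{commute} it is alternating, so it defines a homomorphism
$b:\wedge^2H\to M$.

Modulo the image of $b$, the elements $t_{ij}(h)$ and $t_{jk}(a)$ commute, and
\eqref{relation} and \eqref{commute} show that $t_{jk}$ is a homomorphism. Thus
$T/b(\wedge^2H)$ is generated by the images of the $d-1$ commuting homomorphisms
$t_{1d},\dots,t_{d-1,d}$. Its order is at most $|H|^{d-1}=|H^d_0|$, and so $b$ maps
onto $M$.
\end{proof}

\section{Arithmetic of the Different}

Let $q$ be prime to $d!$. We denote by $\cf_n$ the set of isomorphism classes of
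extensions $K/\FF_q(t)$ of degree $d$ in which $\infty$ splits completely and for
which the discriminant of $\co_K$ is squarefree of degree $n$, together with an
ordering $\infty_1,\dots,\infty_d$ of the places above $\infty$. The corresponding
maps $C\to\PP^1$ are simply branched, so they have monodromy group $S_d$ and no
automorphisms. Each field is therefore counted $d!$ times, and the ordering has no
effect on averages.

We have
$$
\Cl(\co_K)=\Pic(C)/\langle\infty_1,\dots,\infty_d\rangle
\quad\text{and}\quad
\omega_C=R-2\sum\infty_i,
$$
and the ramification divisor $R$ is the divisor of $\fd_K$. Hecke's theorem takes
the following form \cite{armitage,weil}.

\begin{fact}\label{hecke}
For a curve $C$ over a finite field, $\omega_C$ lies in $2\Pic(C)$.
\end{fact}

\subsection{Moments}\label{moments}

It is no harder to treat the canonical class jointly with the places at infinity.
For $w\in H^d$ and $h\in H$, let $E_n(H,w,h)$ be the average over $\cf_n$ of the
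number of homomorphisms $\varphi:\Pic(C)\to H$ such that
$$
\varphi(\Pic^0(C))=H,\qquad\varphi(\infty_i)=w_i\ \text{ for all }i,\qquad
\varphi(\omega_C)=h.
$$
When $w=0$ these are exactly the surjections $\Cl(\co_K)\to H$ that send $\fd_K$
to $h$.

\begin{theorem}\label{main}
There are positive constants $q_0$ and $\delta$, depending only on $d$ and $H$,
with the following property. If $q\geq q_0$ is prime to $N$, then for all
$w\in H^d$ and $h\in2H$ we have
$$
E_n(H,w,h)=\frac{|(\wedge^2H)[q-1]|}{|H|^{d-1}\,|2H|}+O(q^{-\delta n})
$$
as $n\to\infty$ through even integers. If $h\notin2H$, then $E_n(H,w,h)=0$.
\end{theorem}

\begin{proof}
The last statement is Fact~\ref{hecke}. For the rest, we first express the problem
as a count of points.

The group $H^d$ acts on $\ch_n$ by changing the marking. Let $Y$ be the twist of
$\ch_{n,\FF_q}$ whose rational points are covers $D\to C\to\PP^1$ over $\FF_q$,
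with a marking over $\overline\FF_q$ under which Frobenius acts on $\Omega$ as $w$.
The map to $\Conf_n$, the torsor $\ct_n$, and the morphism $\iota$ do not involve
the marking, so they are defined on $Y$.

By class field theory, the geometrically connected $H$-torsors on $C$ correspond to
the homomorphisms $\varphi:\Pic(C)\to H$ that are surjective on $\Pic^0(C)$. Such a
torsor has $|H|^d$ markings compatible with a given ordering of the places at
infinity, and its automorphism group $H$ permutes them freely. Thus each pair
$(K,\varphi)$ with $K\in\cf_n$ and $\varphi(\infty_i)=w_i$ gives exactly
$|H|^{d-1}$ points of $Y(\FF_q)$, and all points arise in this way.

At such a point, Frobenius $F$ acts on the fibre of $\ct_n$ as translation by
$\varphi(R)$. Indeed, for a closed point $P$ of $R$ of degree $e$, choose a
geometric point $z$ of $D$ above $P$, and use $z,Fz,\dots,F^{e-1}z$ as a section
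over $P$. Applying $F$ changes this section only by replacing $z$ with
$F^ez=z+\varphi(P)$. Summing over $P$ gives the claim.

We now estimate
$$S_\chi=\sum_{Y(\FF_q)}\chi(\varphi(R))$$
for each character $\chi$ of $H$. Choose $I$ and $J$ so that
Theorem~\ref{vanishing} holds both for $H$ and for the trivial group, and put
$q_0=(2|c|)^{4I}$ and $\delta=1/(4I)$.

The space $\Conf_n(\CC)$ has the homotopy type of a complex with $2^{n-1}$ cells
(see \cite[\S2]{evw}), and $Y$ has degree at most $|c|^n$ over $\Conf_n$. By
Fact~\ref{comparison}, applied to $\ct_n$, the geometric cohomology of $\cl_\chi$
on $Y$ therefore has total dimension at most $(2|c|)^n$. Since $Y$ is smooth of
dimension $n$, the group $H_c^{2n-i}(\cl_\chi)$ is dual to $H^i(\cl_{\chi^{-1}})$.
By Deligne's theorem, its Frobenius eigenvalues have absolute value at most
$q^{n-i/2}$. So in the Grothendieck--Lefschetz trace formula, the terms with
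$i\geq(n-J)/I$ contribute at most
$$(2|c|)^n\,q^{n-(n-J)/(2I)}=O(q^{(1-\delta)n}).$$

If $\chi^2\neq1$, the remaining terms vanish by Theorem~\ref{vanishing}(2), and
$$S_\chi=O(q^{(1-\delta)n}).$$

If $\chi^2=1$, then $\chi(\varphi(R))=1$ at every point by Fact~\ref{hecke}, so
$S_\chi=|Y(\FF_q)|$. By Proposition~\ref{pi0}, the geometric components of $Y$ that
are defined over $\FF_q$ correspond to the $\FF_q$-points of
$\Hom(\mu_m,\wedge^2H)$, and there are $|(\wedge^2H)[q-1]|$ of these. The
compactly supported cohomology of each such component contains that of $\Conf_n$
as a direct summand. By Theorem~\ref{vanishing}(1), the complementary summand lies
in degrees $2n-i$ with $i\geq(n-J)/I$. Since $\Conf_n$ has $q^n-q^{n-1}$ points,
we get
$$|Y(\FF_q)|=|(\wedge^2H)[q-1]|\,(q^n-q^{n-1})+O(q^{(1-\delta)n}).$$
In particular, taking $H$ to be trivial gives
$|\cf_n|=q^n-q^{n-1}+O(q^{(1-\delta)n})$.

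Finally, the condition $\varphi(\omega_C)=h$ is equivalent to $\varphi(R)=h'$,
where $h'=h+2\sum w_i$ lies in $2H$. There are $|H|/|2H|$ characters with
$\chi^2=1$, and all of them are trivial on $h'$. So the number of points of
$Y(\FF_q)$ satisfying the condition is
$$
\frac1{|H|}\sum_\chi\chi(-h')S_\chi=\frac{|Y(\FF_q)|}{|2H|}+O(q^{(1-\delta)n}).
$$
Dividing by $|H|^{d-1}|\cf_n|$ proves the theorem.
\end{proof}

\subsection{Monogenicity and Root Numbers}\label{applications}

We say that a property holds for a \emph{positive proportion} of fields if the
proportion of $\cf_n$ having it is bounded away from zero for large $n$. The first
consequence of Theorem~\ref{main} is that the exponent $2$ in Hecke's theorem
cannot be replaced by any larger one, even after discarding a set of density zero.

\begin{corollary}\label{powers}
Let $m\geq3$. If $q$ is prime to $d!\,m$ and sufficiently large in terms of $d$
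and $m$, then $\fd_K\notin m\Cl(\co_K)$ for a positive proportion of fields.
\end{corollary}

\begin{proof}
Let $\nu(K)$ be the number of surjections $\Cl(\co_K)\to\ZZ/m$ that send $\fd_K$
to the non-zero element $2$. By Theorem~\ref{main}, the average of $\nu$ has a
positive limit. Moreover, $\nu(K)^2$ is at most the number of homomorphisms
$\Cl(\co_K)\to(\ZZ/m)^2$. This number has bounded average, by the same theorem
applied to the subgroups of $(\ZZ/m)^2$. The Cauchy--Schwarz inequality now shows
that $\nu(K)>0$ for a positive proportion of fields.
\end{proof}

When $q\geq d$, the completion of $\co_K$ at each prime of $\FF_q[t]$ is monogenic,
because a common index divisor must have norm less than $d$. So the obstruction in
the next statement is a global one.

\begin{corollary}
Let $q$ be prime to $d!$ and sufficiently large in terms of $d$.
\begin{enumerate}
\item For a positive proportion of fields, $\co_K$ is not of the form
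$\FF_q[t][\theta]$.
\item If $d\geq5$, then for a positive proportion of fields, $\Spec\co_K$ is not
the zero scheme of a binary form in $\PP^1_{\FF_q[t]}$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\theta$ generates $\co_K$ and has minimal polynomial $f$, then $\fd_K$ is
generated by $f'(\theta)$. If $\Spec\co_K$ is the zero scheme of a binary form,
necessarily of degree $d$, then by adjunction its dualizing sheaf is the
restriction of $\co(d-2)$, so $\fd_K\in(d-2)\Cl(\co_K)$. Apply
Corollary~\ref{powers} with $m=3$ and $m=d-2$, respectively.
\end{proof}

The $L$-function of a non-trivial character $\psi$ of $\Cl(\co_K)$ satisfies
$$L(s,\psi)=\psi(\fd_K)\,q^{(g-1)(1-2s)}L(1-s,\psi^{-1}),$$
where $g$ is the genus of $C$ \cite[Chapter VII]{weil}. Its root number is thus
$\psi(\fd_K)$, and the case $H=\ZZ/m$ of Theorem~\ref{main} gives the following.

\begin{corollary}
Let $q$ be prime to $d!\,m$ and sufficiently large in terms of $d$ and $m$. Let
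$(K,\psi)$ run over the pairs with $K\in\cf_n$ and $\psi$ a character of
$\Cl(\co_K)$ of exact order $m\geq2$. As $n\to\infty$, the root numbers become
equidistributed in the group of squares of $m$th roots of unity.
\end{corollary}

\subsection{Limiting Distributions}\label{distributions}

Fix a prime $p$ and an integer $v\geq0$, with $v\geq1$ if $p=2$. In this section
$q$ is prime to $p\cdot d!$, and $p^v$ is the exact power of $p$ dividing $q-1$. We
say that a quantity $a_{q,n}$ \emph{tends to} $a$ if
$$\lim_{q\to\infty}\ \limsup_{n\to\infty}\ |a_{q,n}-a|=0.$$

We treat two pointed groups $(X,\xi)$ attached to $K\in\cf_n$ at the same time.
The first is the $p$-part of $(\Cl(\co_K),\fd_K)$, and for it we put $u=d-1$. The
second is the $p$-part of $(\Pic^0(C),\,\omega_C-(2g-2)\infty_1)$, and for it we
put $u=0$. For a finite abelian $p$-group $B$, let
$$M(B)=|(\wedge^2B)[p^v]|\cdot|B|^{-u}.$$
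By Theorem~\ref{main}, for $b\in2B$ the average number of surjections
$(X,\xi)\to(B,b)$ tends to $M(B)/|2B|$. In the first case take $w=0$, and in the
second sum over all $w$ with $w_1=0$.

Given a finite abelian $p$-group $A$ and a class $e\in\Ext(A,\FF_p^k)$, let $B_e$ be
the corresponding extension of $A$, and define
$$
m_k(A)=\frac{1}{|\GL_k(\FF_p)|\,|\Hom(A,\FF_p^k)|}\sum_eM(B_e),
\qquad
\mu(A)=\frac1{|\Aut A|}\sum_{k\geq0}(-1)^kp^{\binom k2}m_k(A).
$$
This is the inversion formula of Sawin and Wood \cite{sawin-wood-moments}. We give
the argument in full, since we need to carry the marked element through it.

\begin{theorem}\label{law}
The series for $\mu(A)$ converges absolutely. For $a\in2A$, the proportion of
$\cf_n$ for which $(X,\xi)\cong(A,a)$ tends to
$$\mu(A)\cdot\frac{|\Aut(A)\,a|}{|2A|}.$$
In other words, $X$ is isomorphic to $A$ with limiting probability $\mu(A)$, and
given $X$, the element $\xi$ is distributed as a uniformly random element of $2X$.
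\end{theorem}

\begin{proof}
Let $\rho$ be the rank of $A$. A class $e$ may be regarded as a linear map
$A[p]\to\FF_p^k$. If its kernel has dimension $s$, then $B_e$ has rank $k+s$. Also
$|pB_e|\leq|A|$, so
$$
M(B_e)\leq|\wedge^2B_e|=p^{\binom{k+s}2}\,|\wedge^2(pB_e)|
=O\bigl(p^{\binom k2+ks}\bigr),
$$
with constants depending only on $p$ and $A$. There are $O(p^{k(\rho-s)})$ such
classes. Since $|\Hom(A,\FF_p^k)|=p^{k\rho}$ and $|\GL_k(\FF_p)|\geq p^{k^2}/4$, we
conclude that
\begin{equation}\label{tail}
p^{\binom k2}m_k(A)=O(p^{-k}).
\end{equation}

Now let $\nu_k$ be the number of pairs consisting of a surjection
$\varphi:(X,\xi)\to(A,a)$ and a subgroup of $\ker\varphi$ with quotient isomorphic
to $\FF_p^k$. Such a pair, with a choice of that isomorphism, is the same as a class
$e$ together with a surjection $X\to B_e$ that sends $\xi$ to a lift of $a$, taken
modulo the free action of $\Hom(A,\FF_p^k)$. Exactly $|2B_e|/|2A|$ lifts of $a$ lie
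in $2B_e$. Hence the average of $\nu_k$ tends to $m_k(A)/|2A|$.

If $\ker\varphi$ has rank $j$, then $\varphi$ contributes the Gaussian binomial
coefficient $\binom jk_p$ to $\nu_k$. For $j\geq1$ and $L\geq1$ we have the
identity
$$
\sum_{k<L}(-1)^kp^{\binom k2}\binom jk_p
=(-1)^{L-1}p^{\binom L2}\binom{j-1}{L-1}_p,
$$
and the right side is at most $p^{\binom L2}\binom jL_p$ in absolute value. For
$j=0$ the sum is $1$. So the number of isomorphisms $(X,\xi)\to(A,a)$ differs from
$\sum_{k<L}(-1)^kp^{\binom k2}\nu_k$ by at most $p^{\binom L2}\nu_L$.

For fixed $L$ only finitely many groups $B_e$ are involved, so we may average and
pass to the limit in $n$ and $q$. Then let $L\to\infty$, using \eqref{tail}. The
average number of isomorphisms tends to $\mu(A)|\Aut A|/|2A|$, and dividing by the
order of the stabilizer of $a$ in $\Aut A$ gives the result.
\end{proof}

\begin{example}
Suppose that $p$ is odd and $v=0$. Euler's identity gives
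$$\mu(A)=\frac{1}{|A|^u\,|\Aut A|}\prod_{i>u}(1-p^{-i}),$$
which is the probability measure of Cohen and Lenstra \cite{cohen-lenstra}. As it
has total mass one, the limits in Theorem~\ref{law} may be summed over $A$. Taking
$u=d-1$, we find that the proportion of fields in which the class of the different
has order prime to $p$ tends to
$$\sum_A\frac{\mu(A)}{|A|}=1-p^{-d}.$$
\end{example}

\begin{example}
With the same assumptions on $p$ and $v$, let $r$ be a power of $p$, and restrict
to those $n$ for which $r$ divides $2g-2=n-2d$. The curve $C$ has an $r$-spin
structure over $\FF_q$, that is, a line bundle whose $r$th power is $\omega_C$, if
and only if $\omega_C-(2g-2)\infty_1$ lies in $r\Pic^0(C)$. The proportion of such
curves therefore tends to $\sum_A\mu(A)/|A/rA|$, with $u=0$. For $r=3$ this is about
$0.70$.
\end{example}

\subsection{General Curves of Fixed Genus}\label{general}

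So far our curves have had bounded gonality. If the genus is fixed and $q$ tends to
infinity, the same conclusion holds for all curves. Here the role of
Proposition~\ref{translations} is played by the following case of a result of
Jarvis \cite[Lemma 3.3.6]{jarvis}, which extends that of Sipe \cite{sipe} to pointed
curves.

\begin{fact}\label{torelli}
Let $(C,P)$ be a complex pointed curve of genus $g\geq2$, with Jacobian $J$. The
Torelli group of $(C,P)$ acts on the set of $r$th roots of $\omega_C(-(2g-2)P)$ as
the group of translations by $2J[r]$.
\end{fact}

\begin{theorem}
Fix $g\geq2$ and $r\geq1$. Let $(C,P)$ be a uniformly random pointed curve of genus
$g$ over $\FF_q$, let $X=\Pic^0(C)/r\Pic^0(C)$, and let $\xi\in X$ be the class of
$\omega_C-(2g-2)P$. Let $y$ be a uniformly random element of $X$. As $q\to\infty$
through prime powers prime to $r$, the difference between the distributions of the
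isomorphism classes of $(X,\xi)$ and $(X,2y)$ tends to zero.
\end{theorem}

\begin{proof}
On the moduli stack of pointed curves over $\ZZ[1/r]$, the $r$th roots of
$\omega_C(-(2g-2)P)$ form a torsor under $J[r]$. This gives a homomorphism from the
fundamental group to the group of affine transformations of $(\ZZ/r)^{2g}$. If
Frobenius at $(C,P)$ acts as $z\mapsto Fz+\tau$, then the Kummer sequence and
Lang's theorem identify $(X,\xi)$ with $(\operatorname{coker}(F-1),\tau)$.

The stack has a smooth normal crossings compactification over $\ZZ$
\cite{deligne-mumford}, so by Abhyankar's lemma the geometric monodromy group is
the same in every characteristic prime to $r$. By Fact~\ref{torelli} it contains
the translations by $2J[r]$. Pointed curves with automorphisms form a proper closed
subset and may be ignored. The Chebotarev density theorem
\cite[Theorem 9.7.13]{katz-sarnak} then shows that the Frobenius classes become
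equidistributed in cosets of the geometric monodromy group.

Each coset is stable under adding an element of $2J[r]$ to $\tau$. Thus $(X,\xi)$
and $(X,\xi+2y)$ have asymptotically the same distribution. By Fact~\ref{hecke},
$\xi$ lies in $2X$, so $\xi+2y$ has the same distribution as $2y$.
\end{proof}

\end{document}
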